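\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtA}{Theorem \ref{thm:sing}}
\newtheorem*{mtB}{Theorem \ref{thm:class}}
\newtheorem*{mtC}{Theorem \ref{thm:mumford}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\ps}{ps}
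\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}

\title[Complete intersection compactifications]{Complete Intersection Compactifications of the Moduli Space of Curves and Mumford's Relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper classifies the proper Deligne--Mumford compactifications of $\M_{g,n}$ by reduced local complete intersection curves, for $g\geq 3$ and $g+2n\geq 25$. Only five singularities can occur: the node and four elliptic singularities, each of which separates all of its branches. The compactifications correspond to tilings of the moduli space of tropical curves, and there are superexponentially many. On each of them, the total Chern class of $\E\oplus\E^\vee$ is an explicit combination of the loci of cuspidal curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

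Stable curves and pseudostable curves give two smooth and proper compactifications of $\M_{g,n}$. We determine all compactifications of this kind.

We work over $\mathbb{C}$. Let $\U_{g,n}$ be the stack of connected, reduced, projective, local complete intersection (lci) curves of arithmetic genus $g$ with $n$ distinct smooth marked points. It is smooth and irreducible, and it includes all curves with planar singularities. An \emph{lci compactification} of $\M_{g,n}$ is a non-empty open substack $\X\subset\U_{g,n}$ which is proper and Deligne--Mumford. We do not assume that $\X$ is projective, that it contains every smooth curve, or that it receives a morphism from $\Mb_{g,n}$.

For $m=1,2,3,4$, the \emph{elliptic $m$-fold point} is respectively the cusp, the tacnode, the ordinary planar triple point, and the union of four general concurrent lines in $\mathbb{A}^3$. Such a point is \emph{separating} if normalizing it breaks the curve into $m$ connected components. We call a curve \emph{permissible} if its singularities are nodes and separating elliptic $m$-fold points with $m\leq4$.

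\begin{mtA}
Let $g\geq3$ and $g+2n\geq25$. Every curve in an lci compactification of $\M_{g,n}$ is permissible.
\end{mtA}

Thus no proper Deligne--Mumford stack of reduced lci curves in this range contains a ramphoid cusp, or even an irreducible curve with a tacnode.

What remains is combinatorial. A \emph{packing} of a tropical curve is a choice of disjoint metric balls around its $2$-edge-connected components of genus one. Collapsing the balls produces the combinatorial type of a permissible curve. A \emph{tiling} is a set $S$ of types with finite automorphism groups, closed under generization, such that each stable tropical curve has exactly one packing with type in $S$. Precise definitions are in Section \ref{sec:class}. We write $\Mb_{g,n}(S)$ for the locus of curves with type in $S$.

\begin{mtB}
Let $g\geq3$. The assignment $S\mapsto\Mb_{g,n}(S)$ is a bijection from tilings to lci compactifications by permissible curves. If $g+2n\geq25$, it is a bijection from tilings to all lci compactifications of $\M_{g,n}$.
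\end{mtB}

In this range, $\Mb_{g,n}$ and $\Mb^{\ps}_{g,n}$ turn out to be the only lci compactifications without tacnodes. On the other hand, all five singularities do occur, and for large $g$ there are at least $2^{cg^3}$ compactifications, with $c>0$ an absolute constant.

Our last result computes the failure of Mumford's relation on all of these spaces at once. Let $Z_k\subset\Mb_{g,n}(S)$ be the closure of the locus of curves with $k$ cusps.

\begin{mtC}
For $g\geq3$ and every tiling $S$, the following holds in $A^*(\Mb_{g,n}(S))_{\mathbb{Q}}$:
$$(1+\lambda_1+\dots+\lambda_g)(1-\lambda_1+\dots+(-1)^g\lambda_g)=\sum_{k=0}^g\left(-\frac1{24}\right)^k[Z_k].$$
\end{mtC}

\subsection{Context and motivation}

Schubert \cite{Sch} constructed $\Mb_g^{\ps}$ by trading elliptic tails for cusps, and Hassett and Hyeon \cite{HH1} recognized it as the first step of the log minimal model program for $\Mb_g$. Its Hodge classes were compared with the stable ones in \cite{CGR}. Cavalieri and Williams \cite{CW} then found the pseudostable form of Mumford's relation, and asked what part this change of stability condition plays in enumerative geometry. Behind this lies a more basic question: which changes of stability condition exist?

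This is the classification problem posed by Smyth \cite{Sm2}. He solved it under the hypothesis that every rational component has at least three special points. The hypothesis is automatic in genus zero, but in positive genus it rules out tacnodes unless non-Gorenstein singularities are also admitted. Without it, Bozlee, Kuo and Neff \cite{BKN} classified the Gorenstein compactifications in genus one, and Battistella, Di Lorenzo and Pernice \cite{BDP} extended their result to Artin stacks. Battistella \cite{Ba} constructed examples in genus two, which contain singularities of genus two.

In higher genus, Codogni, Tasin and Viviani \cite{CTV} and Gori \cite{Go} studied stacks of curves with nodes, cusps and tacnodes. The later steps of the log minimal model program \cite{HH2,AFSW} and the recent compactifications of Gori, Modin and Pernice \cite{GMP} are Artin stacks with infinite stabilizers. All of these works fix a class of singularities of type $A$ in advance. To our knowledge, there was no classification in genus $g\geq2$ that allows singularities of unbounded complexity and does not use Smyth's hypothesis.

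The starting point of our proof is an observation in the introduction of \cite{Sm1}: a curve with two adjacent elliptic bridges has no canonical tacnodal replacement with finitely many automorphisms. A related symmetry argument appears in \cite{Sm2}. The difficulty is that an unknown compactification could replace this curve by something else, for instance by rational curves through one very complicated singular point. We exclude this by showing that an lci singularity with few branches has too few deformations to absorb a general curve, while one with many branches has too large a genus. The balls used in the classification come from the genus one theory of \cite{Sm1,RSW,Bo,BKN}.

We do not treat Gorenstein singularities that are not lci. For the finitely many pairs with $g\geq3$ and $g+2n\leq24$, we obtain Theorem \ref{thm:sing} only under the extra hypotheses of Remark \ref{rem:small}.

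\subsection{Structure of the paper}
Section \ref{sec:back} collects the facts we need about singularities and models of curves. In Section \ref{sec:sing} we determine the possible singularities. In Section \ref{sec:class} we prove the classification and construct examples. Section \ref{sec:mumford} is devoted to Mumford's relation.

\section{Background}\label{sec:back}

\subsection{Curve singularities}

A \emph{special point} of the normalization of a pointed curve is a preimage of a singular or marked point. Deformations of the singular points of a curve in $\U_{g,n}$ can be chosen independently, and they extend to deformations of the curve.

Let $\Sigma$ be a reduced lci curve singularity, cut out in $\mathbb{A}^e$ by $f_1,\dots,f_{e-1}\in\m^2$. If it has $r$ branches, its \emph{genus} is $\gamma=\delta-r+1$. Its dualizing module is generated by $\eta=\pm dx_j/J_j$, where $J_j$ is the Jacobian minor omitting $x_j$. A function $f$ on the normalization descends to $\Sigma$ if and only if $\sum\Res(ff'\eta)=0$ for all $f'\in\OO_\Sigma$. The pole order $c_i$ of $\eta$ on the $i$-th branch is the \emph{conductor exponent} of that branch. Since $\sum c_i=2\delta$,
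\begin{equation}\label{eq:cond}
\sum_{i=1}^r(c_i-2)=2\gamma-2.
\end{equation}
Put $s=\sum_j(\operatorname{ord}f_j-1)$. On a branch of multiplicity $m_i$, choose a coordinate $x_j$ of order $m_i$. This gives
\begin{equation}\label{eq:jac}
c_i\geq sm_i-(m_i-1)\geq s.
\end{equation}
The case $s=1$ is that of the singularities $A_k$, so all $c_i\geq2$ unless $\Sigma$ is a node. Therefore the node is the only lci singularity of genus zero, and a singularity with some $c_i\geq3$ has genus at least two.

We also use the inequality between the Tjurina and Milnor numbers of an lci curve singularity (see \cite{DG}):
\begin{equation}\label{eq:tau}
\tau\leq\mu=2\delta-r+1=2\gamma+r-1.
\end{equation}

\begin{remark}\label{rem:leaf}
Suppose a rational component of the normalization has just one special point, $z=0$, with conductor exponent at most $2$. Then $z^2\partial_z$ takes values in the conductor, so it extends by zero to a vector field on the curve. The curve thus has infinitely many automorphisms.
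\end{remark}

\subsection{Models}

Let $R\supset\mathbb{C}$ be a complete discrete valuation ring with uniformizer $t$ and algebraically closed residue field. We pass to finite extensions of $R$ without comment. A \emph{model} of a smooth pointed curve over $\operatorname{Frac}R$ is an extension $\C'\in\U_{g,n}(R)$. It is a normal surface, so it is determined by the set $V$ of components of its special fiber $C'$, regarded as valuations.

There is a birational morphism $\phi:\C\to\C'$ from a regular model whose special fiber is nodal with smooth components $C_v$. We take $\C$ \emph{minimal}, meaning that every rational component which meets the rest of the fiber once and carries at most one marking belongs to $V$. The model $\C$ also dominates the stable model. If $\phi$ is not an isomorphism over a singular point $\Sigma$, then $\phi^{-1}(\Sigma)$ is a connected curve of arithmetic genus $\gamma(\Sigma)$, with one attaching node for each branch \cite{Sm2}.

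Write $\phi^*\omega_{\C'/R}=\omega_{\C/R}(\sum a_vC_v)$, with $a_v=0$ for $v\in V$. For a node $x\in C_v$, let $v(x)$ be the other component through $x$. Adjunction gives
\begin{equation}\label{eq:adj}
\omega_{C_v}\cong\OO\Big(\sum_x(a_v-a_{v(x)}-1)\,x\Big)\quad(v\notin V),\qquad\quad c_x=1+a_{v(x)}\quad(v\in V).
\end{equation}
In particular, $a_v$ varies linearly along a contracted chain of rational curves.

\subsection{Elliptic singularities}

The Gorenstein singularities of genus one are the elliptic $m$-fold points \cite[Appendix A]{Sm1}, and they are lci exactly for $m\leq4$. We call these four singularities \emph{elliptic points}. We use the following facts.

\begin{itemize}
\item[(E1)] An elliptic point with branches at $q_1,\dots,q_m$ is specified by non-zero tangent vectors $v_i$ at the $q_i$, up to a common scalar. Its functions are those with $f(q_1)=\dots=f(q_m)$ and $\sum df(v_i)=0$. The $v_i$ are the leading coefficients of the double poles of $\eta$ \cite[\S2]{Sm1}.
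\item[(E2)] A vector field on the normalization descends if and only if it vanishes at the $q_i$ and has the same first derivative at all of them \cite[\S2.1]{Sm1}.
\item[(E3)] Let $Z$ be a connected unmarked proper subcurve of genus one in the special fiber of a regular nodal model. Suppose no rational component of $Z$ meets the rest of the fiber only once. Then $Z$ contracts to an elliptic $m$-fold point if and only if its $m$ attaching nodes are equidistant from the minimal genus one subcurve of $Z$ \cite[\S2.3]{Sm1}.
\item[(E4)] The singular fibers of the miniversal deformation of an elliptic point are exactly the following. Partition the branches into $k$ blocks, merge the branches in each block into one piece of genus zero, and join the $k$ pieces either in an elliptic $k$-fold point or in a cycle of $k$ nodes. Indeed, the fibers compactify to the $m$-pointed genus one curves with trivial dualizing sheaf and a marking on each component \cite{Pi,LP}, and such curves are listed in \cite[\S3.1]{Sm1}.
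\end{itemize}

\section{Singularities in lci compactifications}\label{sec:sing}

In this section we prove the following theorem.

\begin{theorem}\label{thm:sing}
Let $g\geq3$ and $g+2n\geq25$. Every curve in an lci compactification $\X$ of $\M_{g,n}$ is permissible.
\end{theorem}

The proof rests on a single test family. We first look at its most obvious limits.

\begin{example}\label{ex:triangle}
Consider a regular smoothing of a stable curve $K\cup E_1\cup E_2$ whose dual graph is a triangle, with $E_1,E_2$ unmarked of genus one. Contracting $E_1$ gives a tacnodal limit, and so does contracting $E_2$. A separated stack must choose between the two, and we will see that monodromy forbids a choice. The symmetric alternative is to insert a rational curve at each node and contract both $E_i$. This gives $K$ together with a chain of three rational curves joined by tacnodes, which has a $\mathbb{G}_m$ of automorphisms. We will show that all other non-stable limits fail as well.
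\end{example}

We begin with two local lemmas.

\begin{lemma}\label{lem:deform}
A curve in $\U_{g,n}$ which is not permissible deforms to an irreducible curve whose only singularity is a tacnode.
\end{lemma}

\begin{proof}
We first show that a singularity $\Sigma$ which is neither a node nor an elliptic point deforms to $A_4$. Deformations may be composed, by openness of versality.

\smallskip\noindent\textsc{Embedding dimension two.} The singularity $A_k$ deforms to $A_4$ for $k\geq4$. Otherwise $\Sigma=\{f=0\}$ has multiplicity at least three and is not an ordinary triple point. We may then assume that the cubic part of $f$ is divisible by $y^2$. Give $x,y$ weights $1,2$. Then $f=bx^4+(\text{weight}\geq5)$, and
$$f+\epsilon^2y^2+2\epsilon\sqrt b\,x^2y=(\epsilon y+\sqrt b\,x^2)^2+(\text{weight}\geq5).$$
For small $\epsilon\neq0$ this is an $A_k$ with $k\geq4$.

\smallskip\noindent\textsc{Embedding dimension three.} Let $Q_1,Q_2$ be the quadratic parts of $f_1,f_2$. If these conics meet transversally, then $\Sigma$ has four branches with $c_i=2$, so it is an elliptic point. Otherwise their intersection contains a subscheme of length two, say $(z,y^2)$. After a linear change of generators,
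$$Q_1=zL+by^2,\qquad Q_2=z(m_1x+m_2y+m_3z),$$
with $L$ linear. After a small deformation, $m_1\neq0$.

Replace $f_1$ by $f_1+\epsilon z+ux^2+wxy$, which defines a smooth surface. On this surface $f_2$ has no quadratic part, and its cubic part is
$$-\epsilon^{-1}(ux^2+wxy+by^2)(m_1x+m_2y)+F(x,y),$$
where $F$ is the cubic part of $f_2(x,y,0)$. Suitable $u,w=O(\epsilon)$ cancel the coefficients of $x^3$ and $x^2y$. We are then in the previous case.

\smallskip\noindent\textsc{Embedding dimension $e\geq4$.} The locus $Q_1=Q_2=0$ in $\mathbb{P}^{e-1}$ has positive dimension, so it contains a subscheme of length two. Choose a plane $L_3=\dots=L_{e-1}=0$ containing this subscheme, and replace $f_j$ by $f_j+\epsilon L_j$ for $j\geq3$. The new germ lies on a smooth threefold, where it is cut out by two equations whose conics are not transversal. This is the previous case.

\smallskip
Now $A_4$ deforms to $y^2=x^4(x-\epsilon)$, a tacnode on an irreducible local curve. Smoothing all other singularities gives the desired curve.

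Finally, suppose the curve has a non-separating elliptic point. Choose two branches lying in the same connected component of the normalization at that point. By (E4), the point deforms to a tacnode with these two branches in different blocks. Again we smooth all other singularities.
\end{proof}

\begin{lemma}\label{lem:branches}
An lci singularity of genus $\gamma$ has $r\leq\max\{\frac23(\gamma-1),\frac12(\gamma+16)\}$ branches.
\end{lemma}

\begin{proof}
Choose the equations so that those of order two have linearly independent quadratic parts. If $s\geq5$, then \eqref{eq:cond} and \eqref{eq:jac} give $2\gamma-2\geq3r$.

If $s\leq4$, then either $e\leq4$, or $e=5$ and all four equations have order two. In both cases $\OO_\Sigma/\m^3$ has length at most $17$. So the image of $\OO_\Sigma$ in the $3r$-dimensional space of $2$-jets on the branches has dimension at most $17$. Hence $\delta\geq3r-17$, that is, $\gamma\geq2r-16$.
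\end{proof}

\subsection{The test family}

Put $h=g-3$. Consider the stratum in $\Mb_{g,n}$ of triangles $K\cup E_1\cup E_2$, where $K$ is smooth of genus $h$ and carries all the markings, and the $E_i$ are smooth of genus one. Take its preimage in the Hilbert scheme of pluricanonically embedded stable curves, and blow it up. Over the completed local ring at the generic point of the exceptional divisor, we obtain a stable curve with the following properties.

\begin{itemize}
\item[(T1)] The generic fiber maps to the generic point of $\M_{g,n}$, and each node has the \'etale local equation $xy=t$.
\item[(T2)] The three pointed components define the generic point of $\M_{h,n+2}\times\M_{1,2}\times\M_{1,2}$.
\item[(T3)] The absolute Galois group $G$ of the fraction field contains an element exchanging $E_1$ and $E_2$.
\end{itemize}

Property (T3) holds because the double cover of the stratum which orders the $E_i$ is dominated by the irreducible stack in (T2), and the Hilbert scheme has connected fibers over $\Mb_{g,n}$.

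Since $\X$ is proper, the generic fiber has a model $\C'$ in $\X$ over an extension $R$. We keep the notation $C',V,\C$ of Section \ref{sec:back}. Since $\X$ is separated, \emph{the set $V$ is $G$-invariant}.

\begin{lemma}\label{lem:K}
The component $K$ belongs to $V$.
\end{lemma}

\begin{proof}
Suppose $K$ is contracted to a point $\Sigma\in C'$. It is a singular point, since a stable component cannot lie over a smooth point. Let $\varepsilon\in\{0,1,2\}$ be the number of the $E_i$ contracted to $\Sigma$. Counting the loop of the triangle, we have $\gamma\leq h+\varepsilon+1\leq g$. We claim that
\begin{equation}\label{eq:count}
(3h-3+n+2)+2\varepsilon\leq\tau(\Sigma)-1.
\end{equation}

Lift $\C'$ to an \'etale chart of $\X$. Take the closure of the image of $\Sigma$ in the universal curve over this chart. At a general closed point of the closure, the fiber has a singularity with the same Tjurina number $\tau$. Near this point, the universal curve is \'etale locally pulled back from an algebraic miniversal deformation over $\mathbb{A}^\tau_{\mathbb{C}}$. Thus the germ of $\C'$ at $\Sigma$ is pulled back along a map $\operatorname{Spec}R\to\mathbb{A}^\tau$.

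Let $R_0$ be the intersection of $R$ with the field generated over $\mathbb{C}$ by the $\tau$ coordinates of this map. The valuation is non-trivial on this field, since the singularity gets smoothed. So $R_0$ is a discrete valuation ring. By Abhyankar's inequality, its residue field $k_0$ has transcendence degree at most $\tau-1$ over $\mathbb{C}$.

The germ of $\C'$ at $\Sigma$ is thus a base change of a germ over $R_0$. Apply semistable reduction to the latter over a finite extension of $R_0$, and pull the result back to $R$. We obtain a modification of $\C'$ at $\Sigma$ with nodal special fiber, whose exceptional components and nodes are defined over $\overline{k_0}$.

Complete this modification to a nodal model of the pointed generic fiber. That model dominates the stable model, so $K$ and the $\varepsilon$ elliptic curves are among the components over $\Sigma$. No marking lies over $\Sigma$, so all the special points of these stable components are nodes of the modification. Hence these pointed curves are defined over $\overline{k_0}$, and \eqref{eq:count} follows from (T2).

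Combining \eqref{eq:count} with \eqref{eq:tau} gives
$$3h-1+n+2\varepsilon\leq2\gamma+r-2\leq2h+2\varepsilon+r,$$
and therefore
\begin{equation}\label{eq:many}
r\geq g+n-4.
\end{equation}
When $g+2n\geq25$, the number $g+n-4$ exceeds both $\frac23(g-1)$ and $\frac12(g+16)$. This contradicts Lemma \ref{lem:branches}.
\end{proof}

\begin{proposition}\label{prop:stable}
The limit $C'$ is the stable curve $K\cup E_1\cup E_2$.
\end{proposition}

\begin{proof}
By (T3), either both $E_i$ belong to $V$ or neither does. If both do, then by Lemma \ref{lem:K} every singularity of $C'$ has genus zero. So $C'$ is nodal with finitely many automorphisms, and it is the stable limit.

Suppose that $E_1$ and $E_2$ are contracted, to points $\Sigma_1$ and $\Sigma_2$. We derive a contradiction. All other singularities of $C'$ are nodes. The dual graph of $\C$ is a subdivision of the triangle with trees attached, and we normalize the sides to have length one. A \emph{side tree} is a tree attached at a vertex other than $K$. Side trees carry no markings, so by minimality their leaves belong to $V$. By Remark \ref{rem:leaf}, each such leaf is a branch with conductor exponent at least $3$, at a singular point of genus at least two.

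\smallskip\noindent\textsc{The case $\Sigma_1\neq\Sigma_2$.} Both points have genus one, so there are no side trees and both points are tacnodes. By (E3), the two branches of $\Sigma_i$ lie at the same distance from $E_i$. Some vertex of $V$ lies strictly between $E_1$ and $E_2$, so this distance is less than one.

Hence $C'$ contains a chain of smooth rational curves which are joined to each other by nodes and tacnodes, and to $K$ by nodes. Let $\mathbb{G}_m$ act on these curves with weights $\pm1$, chosen to agree on the two tangent lines at each tacnode. By (E1) the action descends to $C'$, a contradiction.

\smallskip\noindent\textsc{The case $\Sigma_1=\Sigma_2=\Sigma$.} Now $\Sigma$ has genus two. It has two branches on the triangle, which have the same conductor exponent by (T3). Its other branches are the leaves of the side trees. By \eqref{eq:cond}, the list of exponents is one of
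$$(3,3),\qquad(2,2;4),\qquad(2,2;3,3),$$
where the entries after the semicolon belong to leaves.

\emph{Exponents $(3,3)$.} There are no side trees. By \eqref{eq:adj}, $a_v$ increases by $2$ at each step from a branch towards the nearer $E_i$. Let $x$ and $y$ be the two nodes on $E_1$, with $x$ pointing towards $K$. The coefficient of $x$ in \eqref{eq:adj} is $1$, so $\OO_{E_1}\cong\OO_{E_1}(x-y)$. This is impossible on a curve of genus one.

\emph{Exponents $(2,2;4)$.} The unique leaf is $G$-invariant, and so is the path from it to the triangle. By (T3), this path ends at the midpoint of the side $E_1E_2$. The component at the midpoint is a $\mathbb{P}^1$ with coordinate $x/\sqrt t$, where $xy=t$ is the equation of the node $E_1\cap E_2$. The path arrives at a $G$-invariant point of this $\mathbb{P}^1$ other than $0$ and $\infty$. But an element of the inertia group with $\sqrt t\mapsto-\sqrt t$ fixes only $0$ and $\infty$.

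\emph{Exponents $(2,2;3,3)$.} Let $z_1,z_2$ be coordinates on the two leaves, vanishing at $\Sigma$, and let $\eta_i\neq0$ be the coefficient of $dz_i/z_i^3$ in $\eta$. For $f\in\m$, let $f_i$ be the coefficient of $z_i$ in $f$. Then
$$0=\sum\Res(f^2\eta)=\eta_1f_1^2+\eta_2f_2^2.$$
So the vectors $(f_1,f_2)$ form a subspace of dimension at most one. Choose $(b_1,b_2)\neq0$ with $b_1\eta_1f_1+b_2\eta_2f_2=0$ for all $f\in\m$. Let $\xi$ be the vector field equal to $b_iz_i^2\partial_{z_i}$ on the leaves and to zero elsewhere. For $f\in\m$ and $f'\in\OO_\Sigma$,
$$\sum\Res(\xi(f)f'\eta)=f'(\Sigma)\,(b_1\eta_1f_1+b_2\eta_2f_2)=0.$$
Thus $\xi$ preserves $\OO_\Sigma$, and $C'$ has infinitely many automorphisms.
\end{proof}

We can now prove Theorem \ref{thm:sing}.

\begin{proof}
Consider the locus of stable curves $D\cup E$, where $D$ is smooth of genus $g-2$ and carries the markings, and $E$ is smooth of genus one and meets $D$ at two points $p,q$. This locus is irreducible, and $K\cup E_1\cup E_2$ deforms into it. By Proposition \ref{prop:stable} and openness, $\X$ contains its general member.

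Suppose $\X$ contains a curve which is not permissible. By Lemma \ref{lem:deform}, it contains an irreducible curve with a single tacnode. The locus of these is irreducible, so $\X$ contains the curve obtained from a general $(D,p,q)$ by joining $p$ and $q$ in a general tacnode. Smooth this curve so that the tacnode deforms as
$$y^2=x^4+b_2t^2x^2+b_3t^3x+b_4t^4,$$
with general $b_i$. The stable limit is $D\cup E$, where $E$ is $y^2=x^4+b_2x^2+b_3x+b_4$, attached at its two points at infinity. This is a general two-pointed curve of genus one. So the smoothing has two different limits in $\X$, contradicting separatedness.
\end{proof}

\begin{remark}\label{rem:small}
The bound on $g+2n$ is used only in Lemma \ref{lem:K}. That lemma, and hence Theorem \ref{thm:sing}, also holds in two further cases.

\begin{enumerate}
\item \emph{All curves in $\X$ have planar singularities, $g\geq3$ and $g+n\geq11$.} Here $\gamma\geq\binom{r-1}{2}$, which contradicts \eqref{eq:many}.
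\item \emph{$g\geq5$ and $\X$ is semistable in the sense of \cite{Sm2}}, meaning that every rational component of a normalization has at least two special points. Here $\C$ has no unmarked leaves. If $K\notin V$, then \eqref{eq:adj} gives a canonical divisor supported on the $n+2$ special points of $K$. This is impossible for general points on a curve of genus $h\geq2$.
\end{enumerate}
\end{remark}

\section{Classification by tilings}\label{sec:class}

Throughout this section $g\geq3$. The \emph{type} of a permissible curve records the components of its normalization, with their genera and markings, and records which branches are joined at which nodes and elliptic points. By (E1), the curves of type $\sigma$ form an irreducible locally closed substack $\U_\sigma\subset\U_{g,n}$.

A \emph{generization} of a type is obtained by smoothing some singular points and applying the moves (E4) to others. These operations preserve permissibility. A union of strata $\U_\sigma$ is open exactly when its set of types is closed under generization.

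By (E2), finiteness of the automorphism group depends only on the type. We call a type \emph{rigid} if this group is finite. The log dualizing sheaf of a curve of rigid type is ample, so there are finitely many rigid types.

Let $\Gamma$ be a stable tropical curve of genus $g$ with $n$ legs. Its edges have rational lengths and its legs are infinite rays. Deleting the legs and the separating edges leaves a collection of connected \emph{blocks}. A block of genus one is a \emph{core}.

\begin{definition}
A \emph{packing} of $\Gamma$ assigns a rational radius $\rho_c\geq0$ to each core $c$, subject to the following conditions on the open balls $B_c=\{x:d(x,c)<\rho_c\}$. They are pairwise disjoint, each has at most four boundary points, and $B_c$ meets no block of positive genus other than $c$.

The \emph{type} $\sigma(\rho)$ of a packing is obtained by subdividing $\Gamma$ at the boundary points of the balls. The vertices outside the balls are the components, and the edges outside the balls are the nodes. Each non-empty ball is an elliptic point, with one branch at each of its boundary points.

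A \emph{tiling} is a set $S$ of rigid types which is closed under generization, and such that every $\Gamma$ has exactly one packing $\rho$ with $\sigma(\rho)\in S$. We put $\Mb_{g,n}(S)=\bigcup_{\sigma\in S}\U_\sigma$.
\end{definition}

For each stable graph, the edge lengths admitting a packing of a given type form a finite union of relatively open rational polyhedral cones. So being a tiling is a finite condition: the cones of the types in $S$ must cover the moduli space of tropical curves exactly once.

\begin{example}
Let $\Gamma$ consist of a genus one vertex joined to two vertices of higher genus by edges of lengths $\ell_1\leq\ell_2$. The packings are the radii $0\leq\rho\leq\ell_1$. The radius $0$ gives the stable type. The radius $\ell_1$ gives a separating tacnode, with one branch on a new rational component if $\ell_1<\ell_2$. The intermediate radii give a tacnode on two new rational components, which is not rigid.
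\end{example}

The \emph{tropicalization} of a smooth pointed curve over $\operatorname{Frac}R$ is the dual graph of its stable limit, where a node $xy=t^\ell$ has length $\ell$. Rescaling a tropical curve does not affect its packings or their types.

\begin{lemma}\label{lem:models}
Consider smooth pointed curves with tropicalization $\Gamma$, up to scale.
\begin{enumerate}
\item[(a)] For each packing $\rho$, such a curve has a model whose special fiber has type $\sigma(\rho)$ and whose components are the vertices outside the balls. We call it the \emph{$\rho$-model}. Distinct packings give distinct models.
\item[(b)] Every model whose special fiber is permissible of rigid type is a $\rho$-model.
\item[(c)] Given finitely many packings $\rho$, there are an irreducible variety $B$ and surjective morphisms $\Psi_\rho:B\to\U_{\sigma(\rho)}$ with the following property. For each $b\in B(\mathbb{C})$, some curve with tropicalization $\Gamma$ has $\rho$-models with special fibers $\Psi_\rho(b)$, for all the given $\rho$. This curve can be chosen in any dense open subset of $\M_{g,n}$.
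\end{enumerate}
\end{lemma}

\begin{proof}
(a) After a base change, all lengths and radii are integers. Take a regular nodal model whose dual graph $\widetilde\Gamma$ subdivides the edges of $\Gamma$, and long initial segments of its legs, into unit intervals. The components in the non-empty balls form disjoint subcurves, and each contracts to an elliptic point by (E3). Then contract the remaining rational components that are not vertices of $\sigma(\rho)$. The radii can be recovered from the surviving components.

(b) By Remark \ref{rem:leaf}, the minimal model $\C$ has no unmarked rational leaves, so its dual graph subdivides $\Gamma$. Consider the exceptional curve over an elliptic point. Since the point is separating, the minimal genus one subcurve of this exceptional curve is a core. By (E3), the exceptional curve consists of the vertices in an open ball around the core. These balls form a packing $\rho$.

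The other exceptional curves lie over nodes, so they are chains of two-valent rational vertices. Hence $V$ contains all vertices of $\sigma(\rho)$. Any further vertex of $V$ would be a rational component whose two special points are nodes or markings, contradicting rigidity.

(c) Let $B$ be an irreducible variety parameterizing all pairs consisting of a pointed nodal curve with dual graph $\widetilde\Gamma$ and, at each node $e$, a non-zero element $u_e$ of the tensor product of the two tangent lines. A regular smoothing determines such a pair: if the node is $xy=ut$ to leading order, then $u_e=u\,\partial_x\otimes\partial_y$. Every pair arises from a smoothing. By varying the higher order terms, we can make the generic fiber avoid any given proper closed subset of $\M_{g,n}$.

We compute the special fiber of the $\rho$-model from this pair. Its pointed normalization can be read off directly, so it remains to find the vectors $v_i$ of (E1) for each ball $B_c$. Let $\eta$ generate $\omega_{\C'/R}$ at the corresponding elliptic point. By \eqref{eq:adj}, $a_v=\rho_c-d(v,c)$ on the ball. The form $t^{a_v}\eta$ restricts on the core to a generator of its dualizing sheaf. On each other component in the ball, it has a double pole at the node pointing to the core, and no other zeros or poles. It is therefore determined by the leading coefficient of that pole.

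At a node $xy=ut$, with $x$ the coordinate on the side of the core, we have $t^{-1}dx=-u\,dy/y^2$. So crossing a node multiplies the leading coefficient by $-u$. It follows that $v_i$ is the product of the $u_e$ along the path from the core to the $i$-th branch, times a non-zero factor depending algebraically on the nodal curve. This defines $\Psi_\rho$.

The last edge of each such path lies on no other path, for this ball or any other. So the $v_i$ can be prescribed arbitrarily, and $\Psi_\rho$ is surjective.
\end{proof}

\begin{theorem}\label{thm:class}
Let $g\geq3$. The assignment $S\mapsto\Mb_{g,n}(S)$ is a bijection from tilings to lci compactifications by permissible curves. If $g+2n\geq25$, it is a bijection from tilings to all lci compactifications of $\M_{g,n}$.
\end{theorem}

\begin{proof}
Let $S$ be a tiling. Then $\Mb_{g,n}(S)$ is an open Deligne--Mumford substack of finite type, containing $\M_{g,n}$ as a dense open substack. So it suffices to check the valuative criterion for families with smooth generic fiber. A limit exists by Lemma \ref{lem:models}(a), and it is unique by Lemma \ref{lem:models}(b). Clearly $S$ is determined by $\Mb_{g,n}(S)$.

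Conversely, let $\X$ be an lci compactification by permissible curves. Let $S$ be the set of types $\sigma$ for which $\U_\sigma$ meets $\X$. These types are rigid. Given $\Gamma$, choose a curve in $\X\cap\M_{g,n}$ with tropicalization $\Gamma$. Its limit in $\X$ comes from a packing with type in $S$.

Suppose two packings $\rho\neq\rho'$ of $\Gamma$ have types in $S$. The open sets $\Psi_\rho^{-1}(\X)$ and $\Psi_{\rho'}^{-1}(\X)$ are non-empty, so they meet in the irreducible variety $B$. This gives a curve with two distinct models in $\X$, which is impossible. Hence the packing is unique.

Now let $C$ be any curve with type in $S$. Choose a smoothing of $C$ with generic fiber in $\X$. Both this smoothing and the model in $\X$ of its generic fiber come from packings with type in $S$. So they coincide, and $C\in\X$. Thus $\X=\bigcup_{\sigma\in S}\U_\sigma$. Since $\X$ is open, $S$ is closed under generization.

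The last statement now follows from Theorem \ref{thm:sing}.
\end{proof}

\subsection{Applications}

We first characterize the two classical compactifications.

\begin{corollary}
Let $g\geq3$ and $g+2n\geq25$. There are finitely many lci compactifications of $\M_{g,n}$, and each contains all smooth curves. The only ones without tacnodes are $\Mb_{g,n}$ and $\Mb^{\ps}_{g,n}$.
\end{corollary}

\begin{proof}
The first sentence is immediate from Theorem \ref{thm:class}. If $\X$ has no tacnodes, then by (E4) it has only nodes and cusps. If it has no cusps, it is open and proper in $\Mb_{g,n}$, hence equal to it.

Otherwise its tiling contains the irreducible type with one cusp. The stable type consisting of a smooth curve and a smooth elliptic tail comes from another packing of the same tropical curve, so it is not in the tiling. By openness, no curve of $\X$ has an elliptic tail. Thus $\X$ is open and proper in $\Mb_{g,n}^{\ps}$, hence equal to it.
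\end{proof}

Next we construct tilings, adapting the levels of \cite{BKN}. Examples with only nodes, cusps and tacnodes appear in \cite{CTV}.

The \emph{level} of a non-empty ball is the collection of pairs (genus, set of markings) of the connected components of its complement. We call these pairs its \emph{parts}. Levels of elliptic points, and of genus one subcurves cut off by separating nodes, are defined in the same way; a marking on the subcurve counts as a part of genus zero. Two parts are \emph{complementary} if their genera add up to $g$ and their sets of markings partition $\{1,\dots,n\}$.

\begin{proposition}\label{prop:Q}
Let $Q$ be a set of levels with at most four parts, closed under merging parts. Suppose that no part of a member of $Q$ is complementary to a part of a member of $Q$. Let $S_Q$ be the set of rigid types in which all elliptic points have level in $Q$, and no genus one subcurve cut off by separating nodes has level in $Q$. Then $S_Q$ is a tiling.
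\end{proposition}

\begin{proof}
Under generization, the level of an elliptic point changes by merging parts, and no new separating nodes appear. So $S_Q$ is closed under generization.

Given $\Gamma$, let $\rho^Q_c$ be the largest radius for which the ball around $c$ has level in $Q$ and meets no other block of positive genus. Put $\rho_c^Q=0$ if there is no such radius. Suppose two of these balls overlap. Take a general point of the overlap on the path between their cores. The two smaller balls having this point on their boundary have levels in $Q$ with complementary parts, which is excluded. So $\rho^Q$ is a packing.

By maximality, the boundary of each non-empty ball contains a vertex of $\Gamma$. So each elliptic point has a branch on a stable component, and $\sigma(\rho^Q)$ is rigid by (E2). A genus one subcurve cut off by separating nodes contains the closed ball of radius $\rho_c^Q$ around its core $c$. Its level refines that of a slightly larger ball, so it is not in $Q$. Hence $\sigma(\rho^Q)\in S_Q$.

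Any packing $\rho$ with type in $S_Q$ satisfies $\rho\leq\rho^Q$. If $\rho_c<\rho_c^Q$, then the closed ball of radius $\rho_c$ gives a genus one subcurve cut off by separating nodes with level in $Q$. So $\rho=\rho^Q$.
\end{proof}

\begin{corollary}
For $g\geq15$, some lci compactification of $\M_{g,n}$ contains all five singularities. There is a constant $c>0$ such that, for large $g$ and every $n$, there are at least $2^{cg^3}$ lci compactifications.
\end{corollary}

\begin{proof}
Consider levels with three unmarked parts of positive even genera $g_1,g_2,g_3$, where $g_1+g_2+g_3<\frac g2-1$, and a fourth part containing everything else. There are at least $cg^3$ of these for large $g$, and at least one for $g\geq15$.

After merging, each part has genus either $j$ or $g-1-j$, where $j$ is even and $j<\frac g2-1$. No two such numbers add up to $g$. So any set of these levels generates a set $Q$ as in Proposition \ref{prop:Q}. The curve made of four smooth components through an elliptic point of such a level lies in $\Mb_{g,n}(S_Q)$ exactly when that level was chosen. Hence different sets give different compactifications. By (E4), this curve deforms to curves with each of the other singularities.
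\end{proof}

\section{Mumford's relation for lci compactifications}\label{sec:mumford}

Let $\X=\Mb_{g,n}(S)$. Let $\E$ be the pushforward of the relative dualizing sheaf of its universal curve, and put $\lambda_j=c_j(\E)$. By (E4), $Z_k$ is the locus of curves with at least $k$ elliptic points. If it is non-empty, it is the closure of the stratum of irreducible curves with $k$ cusps and no nodes. It is then irreducible of codimension $2k$.

\begin{theorem}\label{thm:mumford}
For $g\geq3$ and every tiling $S$, the following holds in $A^*(\X)_{\mathbb{Q}}$:
$$c(\E)\,c(\E^\vee)=\sum_{k=0}^g\left(-\frac1{24}\right)^k[Z_k].$$
\end{theorem}

For $\X=\Mb^{\ps}_{g,n}$, this is the pushforward of \cite[Theorem 3.1]{CW} along the contraction $\mathcal{T}:\Mb_{g,n}\to\Mb_{g,n}^{\ps}$. In general there is no morphism $\Mb_{g,n}\to\X$, so we compare the two Hodge bundles on a common alteration.

\begin{proof}
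By semistable reduction \cite{dJ}, there is a generically finite surjection $Y\to\X$ from a smooth projective variety with the following property. The pullback $\pi':\C'\to Y$ of the universal curve receives a birational morphism $\phi$ from a family $\C\to Y$ of pointed nodal curves. Let $\E_{\rm st}$ be the Hodge bundle of $\C$. We break the computation into three steps.

\smallskip\noindent\textsc{Comparing the Hodge bundles.} Since $\C'$ is normal, $\phi_*\OO_\C=\OO_{\C'}$. The Leray spectral sequence gives
$$0\to\E^\vee\to\E_{\rm st}^\vee\to N\to0,\qquad N=\pi'_*R^1\phi_*\OO_\C.$$
The formation of $N$ commutes with base change. Its fiber at $y$ is the direct sum, over the elliptic points of $\C'_y$, of the lines $H^1(\OO)$ of the genus one curves contracted to them. So $N$ is \'etale locally a sum of cyclic modules $\OO_Y/I$, one for each elliptic point. Each ideal $I$ is invertible, since $N$ is a torsion sheaf of projective dimension one.

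Therefore the support $D$ of $R^1\phi_*\OO_\C$ has a finite unramified map $i:D\to Y$, which is \'etale locally the inclusion of a Cartier divisor. Moreover $N=i_*M$ for a line bundle $M$ on $D$. Let $\nu$ be the first Chern class of the normal bundle of $i$, and put $\lambda=-c_1(M)$.

We claim that $\lambda^2=0$. Over the generic point of any subvariety of $D$, the minimal genus one curve lying over the elliptic point is cut off by separating nodes. These nodes persist under specialization. So after an alteration of the subvariety, $M^\vee$ is the pullback of the Hodge bundle of $\Mb_{1,1}$. This proves the claim.

\smallskip\noindent\textsc{Chern classes.} Grothendieck--Riemann--Roch gives
$$\ch(\E^\vee)=\ch(\E_{\rm st}^\vee)+i_*\left(\frac{e^{-\lambda-\nu}-e^{-\lambda}}{\nu}\right).$$
By Mumford's relation \cite{Mu}, $\ch_{2j}(\E_{\rm st})=0$ for $j>0$. Put $\theta=\nu+2\lambda$. Using $\lambda^2=0$, we obtain
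$$p_j:=(2j)!\,\ch_{2j}(\E)=i_*(\nu^{j-1}\theta^j).$$
The $p_j$ are the power sums of the squares of the Chern roots of $\E$. We now find the elementary symmetric functions of these squares.

Let $i^{(k)}:D^{(k)}\to Y$ be the open and closed part of the $k$-fold fiber product of $D$ where the $k$ points are distinct. We give it the refined intersection class \cite{Fu} of codimension $k$. Using subscripts for the factors, define
$$e_k=\frac1{k!}\,i^{(k)}_*(\theta_1\cdots\theta_k),\qquad b_{j,k}=\frac1{k!}\,i^{(k+1)}_*(\nu_0^{j-1}\theta_0^j\,\theta_1\cdots\theta_k).$$
The product $D\times_YD^{(k)}$ consists of $D^{(k+1)}$ and of $k$ copies of $D^{(k)}$ with excess class $\nu$. Hence $p_je_k=b_{j,k}+b_{j+1,k-1}$, where $b_{j,-1}=0$. The alternating sum telescopes:
$$\sum_{j=1}^k(-1)^{j-1}p_je_{k-j}=b_{1,k-1}=k\,e_k.$$
These are Newton's identities, so $c(\E)c(\E^\vee)=\sum_k(-1)^ke_k$ on $Y$.

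\smallskip\noindent\textsc{Pushing forward.} The class $e_k$ has codimension $2k$ and is supported over $Z_k$. So its pushforward to $\X$ is a multiple of $[Z_k]$, and the multiple can be computed over a neighborhood of the generic point of $Z_k$.

Such a neighborhood is an open substack of $\Mb_{g,n}^{\ps}$, and over it $Y$ factors through $\mathcal{T}$. By \cite[Theorem 2.4]{CGR}, $\mathcal{T}^*\lambda_1-\lambda_1$ is the class of the divisor of elliptic tails, with multiplicity one. So $D$ is pulled back from the gluing map $\Mb_{g-1,n+1}\times\Mb_{1,1}\to\Mb_{g,n}$. Let $\psi_\star$ and $\psi_\bullet$ be the cotangent classes at the node on the two factors. Then $\nu=-\psi_\star-\psi_\bullet$ and $\lambda=\psi_\bullet$, so $\theta=\psi_\bullet-\psi_\star$.

Each of the $k$ tails contributes $\int_{\Mb_{1,1}}\psi_\bullet=\frac1{24}$, and the $k!$ orderings of the cusps cancel the factor $1/k!$. Thus $e_k$ pushes forward to $\deg(Y/\X)\,24^{-k}[Z_k]$. The theorem follows from the projection formula.
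\end{proof}

\subsection{Applications}

The degree two part of Theorem \ref{thm:mumford} says that the cuspidal locus has class $[Z_1]=24(\lambda_1^2-2\lambda_2)$ on every $\Mb_{g,n}(S)$. For unmarked curves, this class detects the stable compactification.

\begin{corollary}
For $g\geq25$, the only lci compactification of $\M_g$ on which Mumford's relation holds is $\Mb_g$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:class} and (E4), any other lci compactification $\X$ contains all irreducible curves whose only singularity is one node or one cusp. Fix a smooth curve $K$ of genus $g-1$. Pinching the divisor $p+q$ to a point defines a morphism $K\times K\to\X$. On this surface, $\E^\vee$ is an extension of a trivial bundle by $\OO(-\Delta)$, where $\Delta$ is the diagonal. Hence $\lambda_1^2-2\lambda_2$ has degree $\Delta^2=4-2g\neq0$.
\end{proof}

\end{document}
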